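\documentclass[12pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\sing}{\operatorname{sing}}
\title{Persistent Singularities of Mean Curvature Flow in Higher Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\geq3$ and every codimension at least two, we find an open set of closed submanifolds whose mean curvature flows are singular throughout an interval of time. The persistent singular set has dimension $n-3$ at almost every such time. For $n=3$ we obtain a singular point which moves along a continuous curve, and all of its tangent flows are $F$-stable minimal cones. Hence generic singularities in higher codimension cannot be described by smooth self-shrinkers alone.
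\end{abstract}

\section{Introduction}
A family of $n$-dimensional submanifolds $M_t\subset\R^m$ is a mean curvature flow if its normal velocity is the mean curvature vector $H$. A closed submanifold becomes singular in finite time, and its flow can then be continued in the weak sense of Brakke \cite{Br}. By Huisken's monotonicity formula \cite{Hu}, the tangent flows at a singular point are generated by \emph{self-shrinkers}, the possibly singular solutions of
\[
H=-\frac12X^\perp .
\]
Here $X$ is the position vector. Every minimal cone is a self-shrinker, and the flow it generates is static.

Self-shrinkers are too numerous to classify, so one asks which of them survive a perturbation of the initial data. Colding and Minicozzi \cite{CM1} approached this question through the functional
\[
F(\Sigma,x,t)=\frac{1}{(4\pi t)^{n/2}}\int_\Sigma e^{-\frac{|X-x|^2}{4t}}d\mu ,
\]
and singled out spheres and cylinders as the stable smooth embedded hypersurfaces. It is now known that generic flows of embedded surfaces in $\R^3$ have only spherical and cylindrical singularities \cite{CCMS,CCS,BK}, and only finitely many \cite{DHS}. Flows of hypersurfaces in $\R^4$ with only these singularities are smooth at almost every time \cite{CM2}.

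Lee and Lue \cite{LL}, Andrews, Li and Wei \cite{ALW}, and Arezzo and Sun \cite{AS} extended $F$-stability to higher codimension, with the aim of finding the generic singularities there. Colding and Minicozzi \cite{CM3} bounded the entropy of closed stable shrinking surfaces in terms of the genus. Recently Braxton, Lee and Zhu \cite{BLZ} proved that the M\"obius shrinker of Lee and Wang \cite{LW} is $F$-stable, and asked whether stable shrinkers give a surgery picture for the flow. These works concern smooth self-shrinkers. They leave open whether a generic flow meets only smooth models, and whether it is smooth at most times.

In this paper, we show that both statements fail in every dimension $n\geq3$ and every codimension at least two. We work with \emph{admissible flows}, the usual class of unit-regular and cyclic Brakke flows (Definition \ref{d1}). Every closed submanifold has such a flow. It need not be unique, and our results hold for all of them. We write $\sing_t$ for the singular set at time $t$, and use the $C^\infty$ topology on initial data.

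\medskip\noindent{\bf Theorem \ref{t1} }{\it Let $n\geq3$ and $m\geq n+2$. There are a nonempty open set $\mathcal U$ of closed embedded $n$-dimensional submanifolds of $\R^m$, a bounded open set $\Omega$ and an interval $I$ such that every admissible flow starting in $\mathcal U$ has the following properties.

(i) $\mathcal H^{n-3}(\sing_t\cap\,\Omega)>0$ for every $t\in I$.

(ii) All Gaussian densities in $\Omega\times I$ are at most $1.51$.

(iii) For almost every $t\in I$, the set $\sing_t\cap\,\Omega$ has dimension $n-3$. Outside a subset of dimension at most $n-4$, each of its points has a static tangent flow $C\times\R^{n-3}$, where $C$ is a minimal cone with an isolated singularity.}

\medskip
By (ii), these singularities are not self-intersections of a smooth immersion. The submanifolds in Theorem \ref{t1} are non-orientable, but orientability does not restore regularity.

\medskip\noindent{\bf Theorem \ref{t2} }{\it Let $n\geq5$ and $m\geq n+3$. There are a nonempty open set of closed orientable embedded $n$-dimensional submanifolds of $\R^m$ and an interval $I$ such that every admissible flow starting in this set satisfies $\mathcal H^{n-5}(\sing_t)>0$ for every $t\in I$.}

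\medskip
In dimension three we can describe the singularities much more precisely. Call a cone in $\R^m$ \emph{odd} if its link is a closed embedded minimal surface in $\mathbb S^{m-1}$ with odd Euler characteristic. The cone over the Veronese surface $\mathbb{RP}^2\subset\mathbb S^4$ is odd and has density $3/2$. For $m\geq5$, let $\Theta_0\leq3/2$ be the infimum of the densities of odd cones, and let $\mathcal C$ be the set of odd cones of density $\Theta_0$.

\medskip\noindent{\bf Theorem \ref{t3} }{\it The set $\mathcal C$ is nonempty, and every cone in $\mathcal C$ is $F$-stable.}

\medskip\noindent{\bf Theorem \ref{t4} }{\it Let $m\geq5$. There are a nonempty open set $\mathcal U$ of closed embedded $3$-manifolds in $\R^m$, a ball $B$ and an interval $I$ with the following property. Every admissible flow starting in $\mathcal U$ has exactly one singular point $x(t)$ in $B$ at each time $t\in I$. The curve $x(t)$ is $\frac12$-H\"older continuous, and every tangent flow at $(x(t),t)$ is, for negative times, a static cone in $\mathcal C$.}

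\medskip
Thus $F$-stable \emph{singular} self-shrinkers occur for an open set of smooth initial data, and they last for a positive time. No surgery inside $B$ can remove them, since the flow meets $\partial B$ in a surface which does not bound.

The proof begins with a cone whose link does not bound. We attach a thin tube to it and obtain a smooth closed submanifold. At positive times the tube is invisible to the monotonicity formula and disappears, while the link survives and forces a singularity. For a cone of least density, the same formula bounds the density from above and the topology bounds it from below. This gives $F$-stability. The identity $L^\perp H=H$ of \cite{LL} then shows that all tangent flows are static.

Several ideas come from elsewhere. Liu \cite{Liu} used cobordism to show that area-minimizing submanifolds are not generically smooth, and our results are a parabolic counterpart. Approximation of singular cycles by smooth submanifolds is developed in \cite{ABCD}. The principle that a model of least entropy is stable comes from \cite{CIMW}.

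We do not classify $F$-stable self-shrinkers, and we prove stability of the models only for $n=3$. We also do not determine $\mathcal C$ explicitly; see Remark \ref{r1}.

\section{Weak flows and singularities of small density}
\subsection{Notations and preliminaries}
Let $(\mu_t)$ be an $n$-dimensional integral Brakke flow in $\R^m$. Its Gaussian ratios and its density at $(x,t)$ are
\[
\Theta(x,t;r)=F(\mu_{t-r^2},x,r^2),\qquad \Theta(x,t)=\lim_{r\to0}\Theta(x,t;r).
\]
A point of the spacetime support is \emph{regular} if the flow is a smooth flow of multiplicity one in a spacetime neighborhood of it, and \emph{singular} otherwise. We write $M_t$ for the time $t$ slice of the support. The flow is \emph{unit-regular} if every point of density one is regular. It is \emph{cyclic} if, for almost every $t$, the mod $2$ chain associated with $\mu_t$ has no boundary \cite{W3}.

\begin{defn}\label{d1}
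{\rm An} admissible flow {\rm starting at a closed embedded submanifold $M$ is a unit-regular, cyclic, integral Brakke flow on $[0,\infty)$ which agrees with the classical flow of $M$ for a short time.}
\end{defn}

We use the following known facts.
\begin{itemize}
\item[(F1)] Admissible flows exist, by elliptic regularization with mod $2$ coefficients. Limits of unit-regular cyclic integral flows have the same three properties \cite{Il,W2,W3,SW}.
\item[(F2)] The ratio $\Theta(x,t;r)$ is nondecreasing in $r$. For a flow starting at $M$ this gives
\begin{equation}\label{mono}
\Theta(x,t)\leq\Theta(x,t;r)\leq F(M,x,t),\qquad 0<r\leq\sqrt t.
\end{equation}
The density is at least one on the support. It is upper semicontinuous, also along convergent sequences of flows. If $\Theta(x,t;r)$ is constant for $0<r<r_0$, then the flow is self-similar about $(x,t)$ on $(t-r_0^2,t)$ \cite{Hu,W1}.
\item[(F3)] There is $\epsilon_*>0$ such that a unit-regular flow is smooth, with uniform estimates, where its Gaussian ratios are at most $1+\epsilon_*$. In particular, convergence to a smooth flow of multiplicity one is smooth \cite{W2,SW}.
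\item[(F4)] Suppose that a tangent flow has a spatial spine of dimension $j$. Its \emph{spine dimension} is $j+2$ if it is static, and $j$ otherwise. The set of points at which every tangent flow has spine dimension at most $q$ has parabolic Hausdorff dimension at most $q$. Almost every time slice of this set has dimension at most $q-2$, and is empty if $q<2$ \cite{W1}.
\item[(F5)] (Pseudolocality.) Suppose that $|M_i\cap B_r|\leq Dr^n$ for $r\geq1$, and that $M_i$ converges smoothly with multiplicity one to $S$ in an open set $U$. Let $K\subset U$ be compact and $\eta>0$. Then there is $t_*>0$, depending only on $S\cap U$, $K$, $D$ and $\eta$, such that for large $i$ every admissible flow starting at $M_i$ is smooth in $K\times[0,t_*]$, and is a graph over $S$ there with $C^1$ norm at most $\eta$.
\end{itemize}
For (F5), note that $F(M_i,x,t)$ is at most $1+\epsilon_*$ near $K$ for small $t$. So the flows are smooth there by (\ref{mono}) and (F3), and the estimate is that of \cite{W2} and \cite[Theorem 1.5]{INS}.

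For normal vector fields on a self-shrinker, put $\langle V,W\rangle_e=\int\langle V,W\rangle e^{-|X|^2/4}d\mu$. For compactly supported $V$, put
\[
Q(V)=\langle V,-L^\perp V\rangle_e=\int\Big(|\nabla^\perp V|^2-|\langle A,V\rangle|^2-\frac12|V|^2\Big)e^{-\frac{|X|^2}{4}}d\mu .
\]
On the regular part, for every constant vector $y$, we have \cite[Proposition 4]{LL}
\begin{equation}\label{eig}
L^\perp H=H,\qquad L^\perp y^\perp=\frac12y^\perp .
\end{equation}
On a minimal cone $H=0$. The second variation of $F$ at $(C,0,1)$ in the direction $(V,y,\tau)$ is therefore independent of $\tau$. Up to a positive factor it equals
\begin{equation}\label{second}
Q(V)+\langle V,y^\perp\rangle_e-\frac12|y^\perp|_e^2
\end{equation}
by \cite[Theorem 3]{LL}. The derivation uses only the divergence theorem, which holds across the vertex.

\begin{defn}
{\rm A minimal cone $C$ with an isolated singularity is} $F$-stable {\rm if, for every smooth normal field $V$ with compact support in $C\setminus\{0\}$, there is $y\in\R^m$ for which (\ref{second}) is nonnegative.}
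\end{defn}

\subsection{Singularities of small density}
\begin{lem}\label{l1}
Let $T$ be an $n$-dimensional stationary integral cone of density less than $2$, whose static flow is cyclic. If $T$ is invariant along an $(n-2)$-dimensional subspace, it is a plane of multiplicity one. If $T$ is invariant along an $(n-3)$-dimensional subspace, then $T=C\times\R^{n-3}$, where $C$ is smooth and has multiplicity one away from the origin.
\end{lem}
\begin{proof}
All iterated tangent cones of $T$ are cyclic and have density less than $2$. A cone invariant along $\R^{n-1}$ consists of $q$ half-planes, counted with multiplicity. Here $q$ is even and $q/2<2$. So $q=2$, and the cone is a plane by stationarity.

By Allard's theorem \cite{Al}, a cone invariant along $\R^{n-2}$ is then the product of $\R^{n-2}$ with a cone over a union of great circles. The density bound allows only one circle. A second application of Allard's theorem gives the last statement.
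\end{proof}

\begin{lem}\label{l2}
Consider a unit-regular cyclic integral flow, and let $Z_t$ be the set of points of $\sing_t$ with density at most $1.51$. For almost every $t$ we have $\dim Z_t\leq n-3$. Moreover, outside a subset of dimension at most $n-4$, which is empty if $n=3$, every point of $Z_t$ has a static tangent flow $C\times\R^{n-3}$ with $\sing C=\{0\}$.
\end{lem}
\begin{proof}
Take a tangent flow at a point of $Z_t$. Suppose that its spatial spine has dimension at least $n-1$. Its time $-1$ slice is then $\gamma\times\R^{n-1}$ for a one-dimensional shrinker $\gamma$. As in Lemma \ref{l1}, all tangent cones of $\gamma$ are lines, so $\gamma$ is smooth and embedded. Shrinking curves are planar. Hence each component of $\gamma$ is a line or the circle of radius $\sqrt2$ \cite{AL}. The circle has density $\sqrt{2\pi/e}>1.52$. Thus $\gamma$ is a single line and the point is regular, a contradiction.

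It follows that a tangent flow of spine dimension at least $n-1$ is static. By Lemma \ref{l1} it has the stated form, and its spine dimension is exactly $n-1$. Now apply (F4) with $q=n-1$ and with $q=n-2$.
\end{proof}

\section{The persistence of singularities}
\subsection{The examples}
Let $Y\subset\mathbb S^{k-1}$ be a closed connected embedded submanifold of dimension $d$, with $0<d<k-1$, and let $C\subset\R^k$ be the cone over $Y$. Fix $l\geq0$ and put $n=d+1+l$. We write points of $\R^m=\R^k\times\R^l$ as $(x,z)$. Choose $y_0\in\mathbb S^{k-1}\setminus Y$, and let $\Gamma$ be the closed ray from the origin through $y_0$.

\begin{defn}
{\rm Let $S=\Psi(C\times\R^l)$, where $\Psi$ is a diffeomorphism of $\R^m$ with compact support disjoint from $\Gamma\times\R^l$. A sequence of closed embedded submanifolds $M_i$} approximates {\rm $S$ if
\begin{itemize}
\item[(A1)] $|M_i\cap B_r|\leq Dr^n$ for all $r\geq1$, with $D$ independent of $i$;
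\item[(A2)] $M_i\to S$ as Radon measures;
\item[(A3)] $M_i\to S$ smoothly, with multiplicity one, on compact subsets of the complement of $\Gamma\times\R^l$.
\end{itemize}}
\end{defn}

By (A1) and (A2), we have
\begin{equation}\label{conv}
F(M_i,p,t)\to F(S,p,t)\quad\mbox{locally uniformly on }\R^m\times(0,\infty).
\end{equation}

\begin{lem}\label{l3}
Every such $S$ is approximated by a sequence $M_i$. We can take $M_i$ diffeomorphic to $Y\times\mathbb S^1$ if $l=0$, and to $Y\times\mathbb S^1\times\mathbb S^l$ if $l>0$.
\end{lem}
\begin{proof}
It suffices to treat $\Psi=\mathrm{id}$ and then apply $\Psi$. Let $U\subset\mathbb S^{k-1}$ be a small closed cap centered at $y_0$ and disjoint from $Y$.

We first join $Y$ to a copy of itself in $U$. Map the closed unit ball, minus a point of $\partial U$, conformally onto $\{x_k\geq0\}$, so that $\mathbb S^{k-1}\setminus U$ goes to $\{x_k=0,\ x_1>0\}$. Rotate the image of $Y$ in the $(x_1,x_k)$-plane through all angles in $[0,\pi]$, and map back. This gives an embedded $W\cong Y\times[0,1]$ in the ball with $\partial W=Y\cup Y'$, where $Y'\subset U$. After an isotopy fixing $\partial W$, we may assume that $W$ is conical near $\partial W$ and that $0\notin W$.

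Let $\varphi_s$ be the gradient flow of $\langle\cdot,y_0\rangle$ on $\mathbb S^{k-1}$. For $s\geq0$ it maps $U$ into itself, with Lipschitz constant at most $ce^{-s}$. Choose smooth functions $\sigma_i\geq0$ on $[-\log i,\log i]$ which vanish near the endpoints, satisfy $|\sigma_i'|\leq2$, and tend to infinity locally uniformly. Let $\iota$ be the inversion in the unit sphere, and set
\[
\widehat M_i=i^{-1}W\ \cup\ \big\{r\omega:\ i^{-1}\leq r\leq i,\ \omega\in Y\cup\varphi_{\sigma_i(\log r)}(Y')\big\}\ \cup\ i\,\iota(W).
\]
This is a smooth embedded copy of the double of $W$, contained in $B_{ci}$.

The three pieces satisfy (A1) by scaling and the bound on $\sigma_i'$. The tube swept out by $Y'$ has volume element at most $cr^de^{-d\sigma_i(\log r)}\,dr\,d\mu_{Y'}$, so its volume tends to zero locally. On a compact set disjoint from $\Gamma$, $\widehat M_i$ equals $C$ for large $i$. This proves the lemma for $l=0$.

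For $l>0$, fix $e\in\mathbb S^l$, and let $M_i$ be the image of $\widehat M_i\times\mathbb S^l$ under
\[
(x,\theta)\mapsto\big(x_1,\dots,x_{k-1},\,(x_k+i^2)\theta-i^2e\big)\in\R^{k-1}\times\R^{l+1}.
\]
For large $i$ this is an embedding. Identify $\R^{l+1}=\R e\oplus\R^l$. After the sphere is rescaled by $i^2$ about $e$, these maps converge smoothly on bounded sets to the identity of $\R^k\times\R^l$. This gives (A2) and (A3). A point of $M_i\cap B_r$ has $|x|\leq r$ and $|\theta-e|\leq cr/i^2$, which gives (A1).
\end{proof}

We can choose neighborhoods $\mathcal U_i$ of the $M_i$ so small that every sequence $M_i'\in\mathcal U_i$ approximates $S$, with one constant $D$. If a statement holds for large $i$ along every such sequence and every choice of admissible flows, then it holds on all of $\mathcal U_i$ for large $i$. This is how we obtain the open sets in our theorems.

\subsection{The persistence in all dimensions}
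The next lemma says that the tube disappears and the link survives.

\begin{lem}\label{l4}
Suppose that $M_i$ approximates $S$, and let $R\geq1$ be sufficiently large in terms of $S$ and $D$. For large $i$, every admissible flow starting at $M_i$ satisfies the following for all $t\in[1,6]$.

(i) There are no singular points in $\{R\leq|x|\leq4R,\ |z|\leq R\}$.

(ii) For $R\leq\rho\leq4R$ and $|z|\leq R$, the sphere $\{|x|=\rho\}\times\{z\}$ meets $M_t$ transversally in a manifold diffeomorphic to $Y$.
\end{lem}
\begin{proof}
Rescale space by $R^{-1}$ and time by $R^{-2}$. This preserves (A1). Let $K$ be the closed $\delta$-neighborhood of
\[
(C\times\R^l)\cap\{1/2\leq|x|\leq5,\ |z|\leq2\},
\]
where $\delta$ is so small that $K$ is disjoint from $\Gamma\times\R^l$. For large $R$, the rescaled limit equals $C\times\R^l$ near $K$. By (F5), there is $t_*$ independent of $R$ such that, for large $i$, the rescaled flow is a $C^1$-small graph over $C\times\R^l$ in $K\times[0,t_*]$. We require $6R^{-2}\leq t_*$.

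Let $p$ be a point of $\{1\leq|x|\leq4,\ |z|\leq1\}$ outside $K$. It has distance at least $\delta$ from $R^{-1}S$. Hence $F(R^{-1}S,p,t)<1/2$ for $t\leq6R^{-2}$, if $R$ is large. By (\ref{mono}) and (\ref{conv}), for large $i$ no such $(p,t)$ with $R^{-2}\leq t\leq6R^{-2}$ lies in the support. So the flow in this region consists of the small graph alone, and both claims follow.
\end{proof}

\begin{lem}\label{l5}
In Lemma \ref{l4}, suppose that $\chi(Y)$ is odd. Then for every $t\in[1,6]$ and every $|z|<R$, the disc $\{|x|\leq R\}\times\{z\}$ contains a point of $\sing_t$.
\end{lem}
\begin{proof}
Suppose not. Since $\sing_t$ is closed, the discs over all $z'$ near $z$ are also free of singular points. By Sard's theorem one of them is transverse to $M_t$. By Lemma \ref{l4}(ii), the intersection is a compact $(d+1)$-manifold whose boundary is diffeomorphic to $Y$. The boundary of a compact manifold has even Euler characteristic, so this is impossible.
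\end{proof}

\begin{thm}\label{t1}
Let $n\geq3$ and $m\geq n+2$. There are a nonempty open set $\mathcal U$ of closed embedded $n$-dimensional submanifolds of $\R^m$, a bounded open set $\Omega$ and an interval $I$ such that every admissible flow starting in $\mathcal U$ has the following properties.

(i) $\mathcal H^{n-3}(\sing_t\cap\,\Omega)>0$ for every $t\in I$.

(ii) All Gaussian densities in $\Omega\times I$ are at most $1.51$.

(iii) For almost every $t\in I$, the set $\sing_t\cap\,\Omega$ has dimension $n-3$. Outside a subset of dimension at most $n-4$, each of its points has a static tangent flow $C\times\R^{n-3}$, where $C$ is a minimal cone with an isolated singularity.
\end{thm}
\begin{proof}
Take $l=n-3$ and $k=m-l\geq5$. Let $Y\subset\mathbb S^4\subset\mathbb S^{k-1}$ be the Veronese surface, which is minimal and has area $6\pi$ and $\chi(Y)=1$. Let $S$ be the product of its cone with $\R^l$. Set $\Omega=\{|x|<2R,\ |z|<R\}$, $I=[1,6]$, and $\mathcal U=\mathcal U_i$ with $i$ large.

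By Lemma \ref{l5}, $\sing_t\cap\,\Omega$ projects onto a ball in $\R^l$, which proves (i). Since $S$ is a minimal cone of density $3/2$, monotonicity gives $F(S,p,t)\leq3/2$ for all $p$ and $t$. So (ii) follows from (\ref{mono}) and (\ref{conv}). Finally, (iii) follows from (i), (ii) and Lemma \ref{l2}.
\end{proof}

\begin{thm}\label{t2}
Let $n\geq5$ and $m\geq n+3$. There are a nonempty open set of closed orientable embedded $n$-dimensional submanifolds of $\R^m$ and an interval $I$ such that every admissible flow starting in this set satisfies $\mathcal H^{n-5}(\sing_t)>0$ for every $t\in I$.
\end{thm}
\begin{proof}
Take $l=n-5$ and $k=m-l\geq8$, and let $Y$ be the standard embedding of $\mathbb{CP}^2$ in $\mathbb S^7\subset\mathbb S^{k-1}$. The manifolds of Lemma \ref{l3} are orientable, and $\chi(Y)=3$. Apply Lemma \ref{l5}.
\end{proof}

The cone used in this proof is minimal with density $27/16<2$. So these singularities are not self-intersections either.

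\section{The stability of the singularity models}
From now on $n=3$, $l=0$ and $k=m\geq5$.

\subsection{Odd cones of least density}
\begin{lem}\label{l6}
The set $\mathcal C$ is nonempty, and its links form a compact set in the smooth topology. There is $\epsilon_0>0$ such that no odd cone has density in $(\Theta_0,\Theta_0+\epsilon_0]$.
\end{lem}
\begin{proof}
A sequence of odd cones of density at most $1.51$ has a subsequence converging to a stationary integral cone. The limit is cyclic by (F1). By Lemma \ref{l1} and Allard's theorem, the links converge smoothly with multiplicity one, so the limit is odd. This proves the first statement.

By the \L ojasiewicz--Simon inequality \cite[Theorem 3]{Si}, all minimal surfaces sufficiently close to a given closed minimal surface in $\mathbb S^{m-1}$ have the same area. Together with compactness, this gives the gap.
\end{proof}

Note that $\Theta_0>1$. Also, the link of a cone in $\mathcal C$ is connected, because each component has area at least $4\pi$.

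Let $B$ be a closed ball whose boundary contains no point of $\sing_t$. We say that $B$ is \emph{odd} or \emph{even} at time $t$ according to the parity of $\chi(M_t\cap\partial B)$, after a small change of radius which makes the intersection transverse. Since boundaries have even Euler characteristic, the parity is well defined and additive. That is, if finitely many disjoint balls in the interior of $B$ contain $\sing_t\cap B$ in their interiors, then the parity of $B$ is the sum of their parities.

\begin{lem}\label{l7}
Consider a unit-regular cyclic integral flow, a closed ball $B$ and a compact interval $J$ of positive length. Suppose that $B$ is odd at every time in $J$, and that $\Theta\leq1.51$ on $B\times J$. Then for every $t\in J$ there is $x\in B$ with $\Theta(x,t)\geq\Theta_0$.
\end{lem}
\begin{proof}
By upper semicontinuity, it suffices to treat almost every $t$. By Lemma \ref{l2}, we may assume that every $x\in\sing_t\cap B$ has a static tangent cone with an isolated singularity. If one of these cones is odd, we are done.

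Suppose that none is. By (F3), each $x\in\sing_t\cap B$ has a radius $r_x$ such that $\overline B_{r_x}(x)$ lies in the interior of $B$, the annulus $\overline B_{r_x}(x)\setminus B_{r_x/10}(x)$ contains no singular point at time $t$, and $\overline B_{r_x/3}(x)$ is even. Cover $\sing_t\cap B$ by finitely many balls $B_{r_x/10}(x)$.

Among their centers choose one, $x_1$, with the largest radius $r_1$. Any other center $x$ satisfies either $|x-x_1|<r_1/10$ or $|x-x_1|>r_1$. In the first case $B_{r_x/10}(x)\subset B_{r_1/3}(x_1)$, and we discard $x$. In the second case $\overline B_{r_x/3}(x)$ is disjoint from $\overline B_{r_1/3}(x_1)$. Repeating this with the remaining centers, we cover $\sing_t\cap B$ by disjoint even balls. Then $B$ is even, a contradiction.
\end{proof}

\subsection{The $F$-stability}
\begin{thm}\label{t3}
The set $\mathcal C$ is nonempty, and every cone in $\mathcal C$ is $F$-stable.
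\end{thm}
\begin{proof}
The first claim is part of Lemma \ref{l6}. Let $C\in\mathcal C$. For $y\neq0$ we have $y^\perp\not\equiv0$. Otherwise $C$ would be invariant along a line, and so smooth at the origin.

By the monotonicity formula for the static flow, $F(C,y,t)$ is nondecreasing in $t$ and tends to $\Theta_0$ as $t\to\infty$. The equality $F(C,y,1)=\Theta_0$ would force $y^\perp\equiv0$. Hence
\[
F(C,y,1)<\Theta_0=F(C,0,1)\quad\mbox{for }y\neq0 .
\]
Moreover, $F(C,ay,1)=F(C,y,a^{-2})$ is nonincreasing in $a>0$. So the inequality is uniform outside any neighborhood of $y=0$.

Suppose that $V$ makes (\ref{second}) negative for every $y$. Let $C_s$ be the graph of $sV$ over $C$, and put $G(s,y)=F(C_s,y,1)$. Then $(0,0)$ is a critical point of $G$. Its Hessian in the direction $(a,y)$ is a positive multiple of
\[
a^2Q(V)+a\langle V,y^\perp\rangle_e-\frac12|y^\perp|_e^2 ,
\]
which is negative definite. Also $G(s,\cdot)\to G(0,\cdot)$ uniformly as $s\to0$. We can therefore fix a small $s\neq0$ such that
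\[
\sup_{y\in\R^m}F(C_s,y,1)<\Theta_0 .
\]

Write $C_s=\Psi(C)$, where $\Psi$ is supported near the support of $V$ and away from $\Gamma$. By Lemma \ref{l3} and (F1), there are $M_i$ approximating $C_s$ and admissible flows starting at them. Take $R$ as in Lemma \ref{l4}. By continuity, (\ref{mono}) and (\ref{conv}), there is $\delta\in(0,1)$ such that $\Theta<\Theta_0$ on $\overline B_R\times[1,1+\delta]$ for large $i$. But $\overline B_R$ is odd at these times by Lemma \ref{l4}. This contradicts Lemma \ref{l7}.
\end{proof}

We now use stability to show that a self-shrinker which resembles a cone of $\mathcal C$ at every scale is itself a cone.

\begin{lem}\label{l8}
There is $\eta>0$ with the following property. Let $\Sigma^3\subset\R^m$ be a self-shrinker which is smooth away from a point $p$ with $|p|\leq\eta$. Suppose that for every $r>0$, the part of $r^{-1}(\Sigma-p)$ in $B_2\setminus B_{1/2}$ is a graph over some cone of $\mathcal C$, with $C^2$ norm at most $\eta$. Then $H\equiv0$.
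\end{lem}
\begin{proof}
Let $Y$ be the link of a cone $C\in\mathcal C$. We claim that
\begin{equation}\label{link}
\int_Y\big(|\nabla^\perp W|^2-|\langle A,W\rangle|^2\big)d\mu\geq0
\end{equation}
for all sections $W$ of the normal bundle of $C$ along $Y$. Otherwise this form has an eigenfield $W$ with eigenvalue $-\kappa<0$. The fields $y^\perp$ are constant along rays, so by (\ref{eig}) they lie in the kernel of the form. Hence they are orthogonal to $W$. For $V=\zeta(r)W$ we then have $\langle V,y^\perp\rangle_e=0$ and
\[
Q(V)=\int_Y|W|^2d\mu\int_0^\infty\Big(\zeta'^2-\frac{\kappa\zeta^2}{r^2}-\frac{\zeta^2}{2}\Big)r^2e^{-\frac{r^2}{4}}dr .
\]
This is negative for a suitable cutoff $\zeta$ of the constant $1$, contrary to Theorem \ref{t3}.

Now put $\rho=|X-p|$ and $\nu=\nabla\rho/|\nabla\rho|$ on $\Sigma$. Below, $o(1)$ denotes a quantity which tends to zero with $\eta$, uniformly by the compactness of $\mathcal C$. We have
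\[
|\nabla\rho|=1+o(1),\qquad \rho|H|=o(1),\qquad \rho|A|\leq c,
\]
where $c$ depends only on $\mathcal C$. Fix $R_1$ with $c^2/R_1^2\leq1/8$.

Let $V$ be a normal field with compact support in $\Sigma\setminus\{p\}$. For $r\leq R_1$, consider the level set $S_r=\{\rho=r\}$. After scaling, its metric and the restrictions to it of the normal connection and of $A$ are $C^0$-close to those of a link. The weight $w=e^{-|X|^2/4}/|\nabla\rho|$ is constant on $S_r$ up to a factor $1+o(1)$. So (\ref{link}) gives
\[
\int_{S_r}\big(|\nabla^\perp V|^2-|\nabla^\perp_\nu V|^2-|\langle A,V\rangle|^2\big)w\geq-\frac{o(1)}{r^2}\int_{S_r}|V|^2w .
\]
Where $\rho\geq R_1$ we use $|A|^2\leq1/8$ instead. The coarea formula yields
\begin{equation}\label{lower}
Q(V)\geq|\nabla_\nu^\perp V|_e^2-o(1)|\rho^{-1}V|_e^2-\frac58|V|_e^2 .
\end{equation}

Since $\Delta\rho=(2+o(1))/\rho$ and $|X|\leq\rho+\eta$, for small $\eta$ we have
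\[
e^{\frac{|X|^2}{4}}\operatorname{div}\Big(e^{-\frac{|X|^2}{4}}\frac{\nabla\rho}{\rho}\Big)\geq\frac1{2\rho^2}-1 .
\]
Multiplying by $|V|^2e^{-|X|^2/4}$ and integrating by parts gives the Hardy inequality
\[
|\rho^{-1}V|_e^2\leq16|\nabla_\nu^\perp V|_e^2+4|V|_e^2 .
\]
With (\ref{lower}), it follows that $Q(V)\geq-\frac34|V|_e^2$ when $\eta$ is small.

On the other hand, (\ref{eig}) shows that for a cutoff function $\zeta$,
\[
Q(\zeta H)=\int_\Sigma\big(|\nabla\zeta|^2-\zeta^2\big)|H|^2e^{-\frac{|X|^2}{4}}d\mu .
\]
We have $|H|\leq|X|/2$ and $|\Sigma\cap B_r(p)|\leq cr^3$. So we may let $\zeta\to1$, cutting off at $p$ and at infinity, while the gradient term tends to zero. Thus $-|H|_e^2\geq-\frac34|H|_e^2$, and $H\equiv0$.
\end{proof}

\subsection{The tangent flows}
\begin{thm}\label{t4}
Let $m\geq5$. There are a nonempty open set $\mathcal U$ of closed embedded $3$-manifolds in $\R^m$, a ball $B$ and an interval $I$ with the following property. Every admissible flow starting in $\mathcal U$ has exactly one singular point $x(t)$ in $B$ at each time $t\in I$. The curve $x(t)$ is $\frac12$-H\"older continuous, and every tangent flow at $(x(t),t)$ is, for negative times, a static cone in $\mathcal C$.
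\end{thm}

We first set up the notation and prove one more lemma. Let $M_i$ approximate a cone of $\mathcal C$, take admissible flows starting at the $M_i$, and fix $R$ as in Lemma \ref{l4}. By (\ref{mono}) and (\ref{conv}), there are $\epsilon_i\to0$ such that
\begin{equation}\label{pinch}
\Theta(x,t;r)\leq\Theta_0+\epsilon_i\quad\mbox{for }|x|\leq5R,\quad 1\leq t\leq6,\quad 0<r\leq\sqrt t .
\end{equation}
Call $(x,t)$ a \emph{core point} if $|x|\leq R$, $3\leq t\leq5$ and $\The(x,t)\geq\Theta_0$. By Lemmas \ref{l4} and \ref{l7}, for large $i$ there is a core point at every time in $[3,5]$.

We say that the flow is \emph{$\eta$-conical} at $(x,t)$ and scale $r$ if its parabolic rescaling by $r^{-1}$ about $(x,t)$ satisfies two conditions. It has no singular points in $(B_{1/\eta}\setminus B_\eta)\times[-2,0]$. And in $(B_{4R}\setminus B_{1/4})\times[-2,0]$ it is a graph over a static cone of $\mathcal C$, with $C^3$ norm at most $\eta$.

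\begin{lem}\label{l9}
For every small $\eta>0$ and all large $i$, the flow is $\eta$-conical at every core point and at every scale $r\in(0,1]$.
\end{lem}
\begin{proof}
For a core point $(x,t)$, let $P(r)$ be the statement that $\overline B_{3Rr}(x)$ is odd at all times in $[t-2r^2,t-r^2]$. The sphere $\partial B_{3R}(x)$ encloses $B_R$ and lies in $\{2R\leq|y|\leq4R\}$, so Lemma \ref{l4} gives $P(1)$. If $\eta$ is small and the flow is $\eta$-conical at scale $r$, then $P(r')$ holds for all $r'\in[r/2,r]$. By induction, it suffices to prove that for large $i$, $P(r)$ implies that the flow is $\eta$-conical at scale $r$.

Suppose that this fails along a sequence of core points $(x_i,t_i)$ and scales $r_i\leq1$. By $P(r_i)$ and Lemma \ref{l7}, there are $x_i'\in\overline B_{3Rr_i}(x_i)$ with $\Theta(x_i',t_i-r_i^2)\geq\Theta_0$. Rescale by $r_i^{-1}$ about $(x_i,t_i)$. The rescaled flows are defined for times greater than $-3$. They have uniformly cubic volume growth by (A1) and monotonicity, so a subsequence converges.

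The limit has density at least $\Theta_0$ at $(0,0)$ and at some point $(x',-1)$. By (\ref{pinch}), its Gaussian ratios about both points are at most $\Theta_0$. It is therefore self-similar about both points. Write it as $\sqrt{-s}\,\Sigma$ for $s\in(-3,0)$. The two self-shrinker equations give
\[
X^\perp=\sqrt{-s}\,(x')^\perp\quad\mbox{on }\Sigma,\ \mbox{ for almost every }s\in(-3,-1).
\]
Hence $X^\perp=0$, and $\Sigma$ is a stationary cone of density $\Theta_0$.

By Lemma \ref{l1}, $\Sigma$ is smooth away from the origin. By (F3), the convergence is smooth on compact subsets of $(\R^m\setminus\{0\})\times(-3,0]$. Now $P(r_i)$ shows that $\Sigma$ is odd, so $\Sigma\in\mathcal C$. The flows are thus $\eta$-conical at scale $r_i$ for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Fix $\eta<1/(4R)$ small enough for Lemmas \ref{l8} and \ref{l9}. Take $i$ so large that Lemma \ref{l9} applies and $\epsilon_i<\min\{\epsilon_0,1/100\}$. Put $\mathcal U=\mathcal U_i$, $B=B_R$ and $I=[4,5]$.

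Let $t\in[3,5]$ and let $(x(t),t)$ be a core point. It is singular because $\Theta_0>1$, and it lies in $B$ by Lemma \ref{l4}. By Lemma \ref{l9}, there is no other point of $\sing_t$ within distance $1/\eta>2R$ of $x(t)$. So $x(t)$ is the only singular point in $B$ at time $t$.

If $3\leq t'<t$ and $r=\sqrt{t-t'}\leq1$, then $\overline B_r(x(t))$ is odd at time $t'$. It therefore contains a singular point, which lies within $\eta r$ of $x(t)$. By Lemma \ref{l4} this point is in $B$, so it is $x(t')$. Hence
\begin{equation}\label{holder}
|x(t')-x(t)|\leq\eta\sqrt{t-t'} .
\end{equation}

Now let $t\in I$, and consider a tangent flow $\sqrt{-s}\,\Sigma$ at $(x(t),t)$, obtained from scales $r_j\to0$. By (\ref{holder}), a subsequence of the points $r_j^{-1}(x(t-r_j^2)-x(t))$ converges to some $p$ with $|p|\leq\eta$. Apply Lemma \ref{l9} at the core points $(x(t-r_j^2),t-r_j^2)$ and pass to the limit. This shows that $\Sigma$ and $p$ satisfy the hypotheses of Lemma \ref{l8}. Therefore $H\equiv0$, and $\Sigma$ is a stationary cone.

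By Lemma \ref{l1}, $\Sigma$ is smooth away from the origin. On large annuli it is a small graph over an odd cone, so it is odd. Its density is $\Theta(x(t),t)$, which lies in $[\Theta_0,\Theta_0+\epsilon_0]$ by (\ref{pinch}). Lemma \ref{l6} gives $\Sigma\in\mathcal C$.
\end{proof}

\begin{rem}\label{r1}
{\rm If a cone of $\mathcal C$ has link $\mathbb{RP}^2$, then it is the Veronese cone by the theorem of Li and Yau \cite{LY}. Any other member of $\mathcal C$ would have as its link a minimal surface with $\chi\leq-1$ and area at most $6\pi$. No such surface is expected to exist; see \cite{WX} for recent area bounds. The proofs above do not depend on this question.}
\end{rem}

\end{document}
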